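\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Nf}{\mathcal N}
\newcommand{\Ht}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\st}{\mathsf t}
\newcommand{\sr}{\mathsf r}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\title[Nonexistence for quasiconvex gradient flows]{Nonexistence of weak solutions for gradient flows of quasiconvex energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the gradient flow of a quasiconvex integral may have no weak solution, not even for a short time. The energy density in the example is smooth, polyconvex, coercive, and of quadratic growth, and the initial datum is a Lipschitz map on the three-dimensional torus. We also prove that, for every $C^1$ quasiconvex density with this growth, a global solution exists if one admits a forcing with arbitrarily small total impulse.
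\end{abstract}
\maketitle

{\small
\noindent{\bf Keywords:} gradient flows, quasiconvexity, polyconvexity, parabolic systems, weak solutions, time discretization.

\smallskip
\noindent{\bf 2020 Mathematics Subject Classification:} 35A01, 35K59, 35K65, 49J45.}

\section{INTRODUCTION}

The purpose of this paper is to give a negative answer to the existence question for gradient flows of quasiconvex integrals. Quasiconvexity is the natural condition for the existence of minimizers in the vectorial calculus of variations, and it allows one to solve every step of the implicit Euler scheme. We show that the evolution equation may nevertheless have no solution.

Let us state the problem. The energy of a map $u\colon\T^n\to\R^m$ is
$$
\E(u):=\int_{\T^n}W(\nabla u)\,dx\,,
$$
where $W$ is quasiconvex, coercive, and has quadratic growth. Given $u_0$ with finite energy, one looks for a distributional solution of
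\begin{equation}\label{flow}
\partial_tu=\dive DW(\nabla u)\,,\qquad u(0)=u_0\,.
\end{equation}
Approximate solutions are easy to construct, but their gradients converge only weakly, and this does not identify the limit of the stresses $DW(\nabla u)$.

Our main result provides, for $n=3$, a smooth polyconvex $W$ and a Lipschitz $u_0$ such that \eqref{flow} has no solution in $L^2(0,T;H^1)$, however small $T>0$ is (see Theorem~\ref{main}). No energy inequality is imposed on the solutions. The stress $DW(F)$ differs from $F$ by a function which is bounded with all its derivatives.

For convex $W$ existence follows from the theory of monotone operators \cite{Bre}. It is also known when the integral $\E$ is convex \cite{BDDMS}, and for some energies depending on the determinant \cite{ESG}. Young measure solutions of nonconvex problems were constructed in \cite{KP} and \cite{Dem}. Convex integration shows that weak solutions of quasiconvex and polyconvex flows can be irregular and nonunique \cite{MRS}, \cite{Yan}, \cite{GKY}. The closest work is the recent paper by Laux \cite{Lau}, who proves global existence and weak--strong uniqueness of measure-valued solutions for quasiconvex energies. He recalls that the existence theory is a long-standing problem, listed by Evans, and points out that the existence of weak solutions given by functions remains open.

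Our example shows that such solutions do not exist in general. Its scope should be made clear. The integrand is not \emph{strictly} quasiconvex, the number $m$ of components is large, and the initial datum is not $C^1$. We do not know whether existence can fail for strongly quasiconvex integrands, or for $n=2$.

A complementary result uses an idea introduced by Dal Maso, Francfort, and Toader \cite{DFT} in the study of crack growth: for a quasiconvex integral, convergence of the energies forces convergence of the stresses. The reason is that the energy lost in the limit is a nonnegative function of a perturbation of the gradient, and the lost stress is its derivative. Together with the stability of minimizers, this idea shows that \eqref{flow} can always be solved up to an arbitrarily small impulse (Theorem~\ref{impulse}). Our counterexample contains oscillations which persist although they carry an excess of energy, and whose excess depends on the gradient of another component. We construct such oscillations in Subsection~\ref{sspot}.

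The initial datum is supported in a sequence of disjoint slabs with thicknesses of order $r_j\to0$. The $j$-th slab acts at times of order $r_j^2$, so that every slab is preceded by infinitely many others. The slabs communicate through a component, the \emph{signal}, which solves a heat equation with a source. Every weak solution has to obey two rules:
\begin{itemize}
\item[(a)] if no earlier slab has produced a source, the $j$-th slab produces one;
\item[(b)] if an earlier slab has produced a source, however small, the $j$-th slab produces none.
\end{itemize}
These rules are incompatible, as in Yablo's paradox \cite{Yab}.

The difficulty is to obtain the discontinuous rule (b) from a smooth integrand. A small signal switches on a resonance, which creates an oscillation whose gradient has size one. The smaller the signal, the weaker the coupling and the higher the frequency. The source depends on the gradient of the oscillation and not on its frequency, so it is suppressed in all cases (see Sections~\ref{integrand} and~\ref{reference}). We do not control the solution when the signal falls between the ranges assigned to two frequencies. We therefore use two copies of the system with overlapping ranges, and prove that in each slab at least one copy coincides with a reference solution (see Section~\ref{proofmain}). The idea of assembling an equation from clocks, amplifiers, and switches is borrowed from Tao \cite{Tao}.

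\section{FORMULATION OF THE PROBLEM}

\subsection{The energy}
Let $\T:=\R/2\pi\mathbb Z$. We consider functions $W\in C^1(\R^{m\times n})$ such that
\begin{equation}\label{growth}
c|F|^2-C\le W(F)\le C(1+|F|^2)
\end{equation}
with $c,C>0$. Such a function is \emph{quasiconvex} if $\int_{(0,1)^n}W(F+\nabla\phi)\,dx\ge W(F)$ for every $F$ and every $\phi\in C^1_c((0,1)^n;\R^m)$. In this case $|DW(F)|\le C(1+|F|)$, and $\E$ is sequentially weakly lower semicontinuous on $H^1$. The function $W$ is \emph{polyconvex} if it is a convex function of the minors of $F$; this implies quasiconvexity. We refer to \cite{Dac} for these facts.

\subsection{Weak solutions}
\begin{definition}
A \emph{weak solution} of \eqref{flow} on $(0,T)$ is a function $u\in L^2(0,T;H^1(\T^n;\R^m))$ such that
$$
\int_0^T\!\!\int_{\T^n}\big(DW(\nabla u)\cdot\nabla\phi-u\cdot\partial_t\phi\big)\,dx\,dt=\int_{\T^n}u_0\cdot\phi(\cdot,0)\,dx
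$$
for every $\phi\in C^\infty_c(\T^n\times[0,T);\R^m)$.
\end{definition}

Then $\partial_tu\in L^2(0,T;H^{-1})$, so that $u\in C([0,T];L^2)$ and the equation can be tested with functions in $L^2(0,T;H^1)$. The next theorem is our main result; its proof is completed in Section~\ref{proofmain}.

\begin{theorem}\label{main}
There exist an integer $m$, a polyconvex function $W\in C^\infty(\R^{m\times3})$, and a Lipschitz map $u_0\colon\T^3\to\R^m$ with the following properties:
\begin{itemize}
\item[(a)] the function $DW(F)-F$ is bounded with all its derivatives, so that \eqref{growth} holds;
\item[(b)] for every $T>0$ problem \eqref{flow} has no weak solution on $(0,T)$.
\end{itemize}
\end{theorem}

The following complement is proved in Section~\ref{discrete}.

\begin{theorem}\label{impulse}
Let $W\in C^1(\R^{m\times n})$ be quasiconvex and satisfy \eqref{growth}, let $u_0\in H^1$, and let $\e>0$. Then there exist a locally bounded measurable function $u\colon[0,\infty)\to H^1$ and a function $\mathcal I\colon[0,\infty)\to L^2$, with $\mathcal I(0)=0$ and total variation at most $\e$, such that $t\mapsto\E(u(t))$ is nonincreasing and
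$$
u(t)=u_0+\int_0^t\dive DW(\nabla u(t'))\,dt'+\mathcal I(t)\qquad\hbox{for every }t\ge0\,.
$$
\end{theorem}

\section{SOME TOOLS}

We identify $\C$ with $\R^2$. Points of $\T^3$ are written as $x=(y,z)$, with $y=(y_1,y_2)$.

\subsection{Two remainders}
A star marks quantities evaluated at a base point $F_*$, and a hat marks increments, as in $\hat F:=F-F_*$. For a $C^1$ function $V$ we set
$$
V(F|F_*):=V(F)-V_*-DV_*\cdot\hat F\,,\qquad V[F,F_*]:=(DV(F)-DV_*)\cdot\hat F\,.
$$
If $V[F,F_*]\ge\mathcal Q(\hat F)$ for every $F$, where $\mathcal Q$ is a quadratic form, integration along segments gives $V(F|F_*)\ge\frac12\mathcal Q(\hat F)$.

By a \emph{null form} we mean a linear combination of $2\times2$ minors. Suppose that for every $F_*$ there is a null form $\Nf$ with $V(F|F_*)\ge\Nf(\hat F)$ for all $F$. Then $V$ is a supremum of affine functions of the minors, hence polyconvex. If $\Nf_y$ is a null form with $C^1$ coefficients on $\T^2$, an integration by parts gives, for $\phi\in H^1$,
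\begin{equation}\label{parts}
\Big|\int_{\T^2}\Nf_y(\nabla_y\phi)\,dy\Big|\le C\|\nabla_y\Nf\|_\infty\int_{\T^2}|\phi||\nabla_y\phi|\,dy\,.
\end{equation}

For a product $V=\beta(e)\varphi(\xi)$, with $F=(e,\xi)$, a direct computation yields
\begin{align}
V(F|F_*)&=\beta_*\,\varphi(\xi|\xi_*)+(D\beta_*\cdot\hat e)(\varphi-\varphi_*)+\beta(e|e_*)\,\varphi\,,\label{prod1}\\
V[F,F_*]&=\beta_*\,\varphi[\xi,\xi_*]+(D\beta_*\cdot\hat e)(\varphi-\varphi_*+D\varphi\cdot\hat\xi)\label{prod2}\\
&\qquad+\beta(e|e_*)\,D\varphi\cdot\hat\xi+\beta[e,e_*]\,\varphi\,.\nonumber
\end{align}

\subsection{The heat operator}
For $g\in L^2(\T^3\times(0,T))$, $T\le1$, let $\Ht g:=\partial_zS$, where $\partial_tS=\Delta S+\partial_zg$ and $S(0)=0$. The energy identity gives
\begin{equation}\label{L2}
\|\Ht g\|_{L^2(\T^3\times(0,t))}\le\|g\|_{L^2(\T^3\times(0,t))}\,.
\end{equation}
Away from the support of $g$, the function $\Ht g$ is the convolution of $g$ with $\partial_z^2\mathcal G$, where $\mathcal G$ is the heat kernel of $\T^3$. Writing $\mathcal G$ as a sum of Gaussians, we see that
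\begin{gather}
\partial_z^2\mathcal G(x,t)>0\quad\hbox{if }\operatorname{dist}(z,2\pi\mathbb Z)^2>2t\,,\label{pos}\\
|\Ht g(x,t)|\le C\|g\|_\infty\quad\hbox{if }g=0\hbox{ on }B_{\sqrt t/2}(x)\times(0,t)\,.\label{far}
\end{gather}
Let $Q_r(x,t):=B_r(x)\times(t-r^2,t)$. The next lemma is an instance of Campanato's iteration \cite{Cam}.

\begin{lemma}\label{epsreg}
There exists $\e_1>0$ with the following property. Let $f=f^{\rm h}+\Ht g$, where $f^{\rm h}$ is a bounded solution of the heat equation, $|g|\le\e_1$, and $g=0$ a.e.\ on $\{f\le1\}$. Then $f(x,t)\le1$ at almost every point such that $|f^{\rm h}|\le\e_1$ on $Q_{\sqrt t/2}(x,t)$.
\end{lemma}

\begin{proof}
Let $m_r$ be the mean of $f$ on $Q_r:=Q_r(x,t)$, and let $E_r^2$ be the mean of $|f-m_r|^2$. Put $r_0:=\sqrt t/2$. Applying \eqref{L2} to the part of $g$ in $B_{\sqrt t}(x)\times(0,t)$, and \eqref{far} to the rest, we get $|m_{r_0}|+E_{r_0}\le C\e_1$.

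If $|m_r|\le1/2$, then $|g|\le2\e_1|f-m_r|$. The function $f-\Ht(g1_{Q_r})$ solves the heat equation in $Q_r$. Interior estimates and \eqref{L2} give, for $\lambda\le1/2$,
$$
E_{\lambda r}\le C(\lambda+\lambda^{-5/2}\e_1)E_r\,,\qquad|m_{\lambda r}-m_r|\le\lambda^{-5/2}E_r\,.
$$
Choose first $\lambda$ and then $\e_1$ small. By induction $E_{\lambda^ir_0}\le2^{-i}E_{r_0}$ and $|m_{\lambda^ir_0}|\le1/2$ for every $i$. Lebesgue's differentiation theorem concludes the proof.
\end{proof}

\subsection{A polyconvex function with stress-free oscillations}\label{sspot}
Let $N=2\nu+1$. We consider matrices $\xi=(\xi_{l\alpha})\in\C^{N\times2}$, with $|l|\le\nu$ and $\alpha=1,2$. Let $\xi(a,y)$ be the matrix whose $l$-th row is $a\,e^{i(ly_1+y_2)}(l,1)$. As a function of $y$, it is the gradient of a periodic map. We set
$$
\mathcal C:=\{\xi(a,y):\ |a-1|\le\delta,\ y\in\T^2\}\,.
$$
The use of plane waves, with a penalization of the distance from the subspace spanned by their gradients, goes back to \v Sver\'ak \cite{Sve}.

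\begin{lemma}\label{pot}
There exist $N$, $\delta\in(0,1/2)$, $c_0>0$, and $P_0\in C^\infty(\C^{N\times2})$, equal to a quadratic form near $0$ and outside a compact set, such that
\begin{itemize}
\item[(a)] $DP_0(\xi)\cdot\xi\ge0$ for every $\xi$, and $DP_0=0$ on $\mathcal C$;
\item[(b)] for every $\xi_*$ there is a null form $\Nf$ with $P_0(\xi|\xi_*)\ge\Nf(\hat\xi)+c_0|\hat\xi|^2$ for every $\xi$;
\item[(c)] there are null forms $\Nf_y$, smooth in $y\in\T^2$, such that $P_0[\xi,\xi_*]\ge\Nf_y(\hat\xi)+c_0|\hat\xi|^2$ for every $\xi$ and every $\xi_*=\xi(a,y)\in\mathcal C$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\C^N$ we use the scalar product $\langle p,p'\rangle:=N^{-1}\re\sum_lp_l\overline{p'_l}$ and its norm $\|\cdot\|$. In the first two steps the constants do not depend on $N$, and only $C_\delta$ depends on~$\delta$.

\emph{Step 1.} Let $\mathcal O$ be the torus parametrized by $E(\theta)_l:=e^{i(l\theta_1/\nu+\theta_2)}$, with $\theta\in\R^2/(2\pi\nu\mathbb Z\times2\pi\mathbb Z)$. The vectors $E$, $\partial_1E$, $\partial_2E$ are orthogonal, with norms in $[1/\sqrt3,1]$. The entries of all derivatives of $E$ have modulus at most~$1$. From
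$$
\langle E(\theta),E(0)\rangle=\cos\theta_2\,\frac{\sin(N\theta_1/2\nu)}{N\sin(\theta_1/2\nu)}
$$
we get $\|E(\theta)-E(\theta')\|\ge c\min\{1,\operatorname{dist}(\theta,\theta')\}$. Hence there is $d_0>0$, independent of $N$, such that the nearest point projection $\mathsf n$ onto $\mathcal O$ is smooth in the $d_0$-neighbourhood $\mathcal U$ of $\mathcal O$.

For $p\in\mathcal U$ let $\varrho(p):=\langle p,\mathsf n(p)\rangle=\max_{\mathcal O}\langle p,\cdot\rangle$. This function is $1$-Lipschitz and $D\varrho=\mathsf n$. We have $p=\varrho\mathsf n+p^\perp$, where $p^\perp$ is orthogonal to $E,\partial_1E,\partial_2E$ at $\mathsf n(p)$, and $(\varrho-1)^2+\|p^\perp\|^2<d_0^2$. Given $p_*\in\mathcal U$, let $\Pi$ be the orthogonal projection onto the real span of $E,\partial_1E,\partial_2E$ at $\mathsf n_*$. We claim that, if $d_0$ is small,
\begin{equation}\label{proj}
\|\mathsf n-\mathsf n_*\|+|\varrho-\varrho_*|\le C\|\Pi\hat p\|\qquad\hbox{for every }p\in\mathcal U\,.
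\end{equation}
Indeed, put $d:=\|\mathsf n-\mathsf n_*\|$. Then
$$
\Pi\hat p=(\varrho-\varrho_*)\mathsf n_*+\varrho\,\Pi(\mathsf n-\mathsf n_*)+\Pi p^\perp\,,\qquad\|\Pi p^\perp\|\le Cd_0d\,.
$$
The component of $\Pi\hat p$ tangent to $\mathcal O$ has norm at least $\varrho(d-Cd^2)-Cd_0d$, which is at least $d/2$ when $d$ is below a small constant. For the other values of $d$, the component along $\mathsf n_*$ has norm at least $\varrho d^2/2-Cd_0\ge c$. Thus $d\le C\|\Pi\hat p\|$, and \eqref{proj} follows.

\emph{Step 2.} Let $\delta\le d_0/16$. Choose a smooth $\vartheta$ supported in $[1-4\delta,1+4\delta]$, with $0\le\vartheta\le C\delta$, $|\vartheta'|\le C$, and $\vartheta'(r)\le r$ for $r\ge0$, with equality for $|r-1|\le\delta$. Let $\kappa_0$ be smooth and nonincreasing on $[0,\infty)$, equal to $1$ near $0$ and to $0$ on $[d_0^2/16,\infty)$. The function
$$
\Theta(p):=\vartheta(\varrho)\,\kappa_0(\|p\|^2-\varrho^2)\,,
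$$
extended by zero, is smooth and supported within distance $d_0/2$ from $\mathcal O$. We have $D\Theta=\alpha\mathsf n+\beta p$, with $\beta:=2\vartheta\kappa_0'$ and $\alpha:=\vartheta'\kappa_0-\varrho\beta$. In $\mathcal U$
$$
|\alpha|\le C,\quad|\beta|\le C\delta,\quad|\alpha-\alpha_*|\le C_\delta\|\hat p\|,\quad|\beta-\beta_*|\le C|\varrho-\varrho_*|+C\delta\|\hat p\|\,.
$$
By \eqref{proj}, for $p,p_*\in\mathcal U$ we obtain
\begin{align*}
\Theta[p,p_*]&=(\alpha-\alpha_*)\langle\mathsf n_*,\hat p\rangle+\alpha\langle\mathsf n-\mathsf n_*,\hat p\rangle+\beta\|\hat p\|^2+(\beta-\beta_*)\langle p_*,\hat p\rangle\\
&\le C\delta\|\hat p\|^2+C_\delta\|\hat p\|\,\|\Pi\hat p\|\,.
\end{align*}
The same bound holds for $p\notin\mathcal U$, since then $D\Theta(p)=0$, and either $D\Theta_*=0$ or $\|\hat p\|\ge d_0/2$. If $p_*\notin\mathcal U$, then $\Theta(p|p_*)=\Theta(p)\le C\delta\|\hat p\|^2$. We can thus fix $\delta$ so that, for every $p$,
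\begin{equation}\label{Theta}
\begin{aligned}
\Theta[p,p_*]&\le\tfrac14\|\hat p\|^2+C_\delta\|\Pi\hat p\|^2&&\hbox{if }p_*\in\mathcal U\,,\\
\Theta(p|p_*)&\le\tfrac14\|\hat p\|^2&&\hbox{if }p_*\notin\mathcal U\,.
\end{aligned}
\end{equation}

\emph{Step 3.} We use the coordinates $p_l:=\xi_{l2}$ and $\zeta_l:=\xi_{l1}-l\xi_{l2}$. We can write $\|\Pi p\|^2=N^{-2}\sum_{l,l'}\mathsf b_{ll'}(p_l,p_{l'})$, where the $\mathsf b_{ll'}$ are real bilinear forms of norm at most $9$, smooth in $\mathsf n_*$. For every bilinear form $\mathsf b$
$$
(l-l')\,\mathsf b(p_l,p_{l'})=\big\{\mathsf b(\xi_{l1},\xi_{l'2})-\mathsf b(\xi_{l2},\xi_{l'1})\big\}-\mathsf b(\zeta_l,p_{l'})+\mathsf b(p_l,\zeta_{l'})\,,
$$
and the term in braces is a null form. Using this for $l\ne l'$, we find a null form $\Nf'$, smooth in $\mathsf n_*$, such that
\begin{equation}\label{diag}
\|\Pi\hat p\|^2\le\Nf'(\hat\xi)+9N^{-1}\|\hat p\|^2+18\|\hat p\|\|\hat\zeta\|\,.
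\end{equation}
Choose $N\ge36C_\delta$ and set
$$
P_0(\xi):=\tfrac12\|p\|^2+K_0\|\zeta\|^2-\Theta(p)\,.
$$
For $K_0$ large, (b) and (c) follow from \eqref{Theta} and \eqref{diag}. Moreover
$\langle D\Theta,p\rangle=\vartheta'\kappa_0\varrho+2\vartheta\kappa_0'\|p^\perp\|^2\le\|p\|^2$,
while on $\mathcal C$ we have $\zeta=0$ and $D\Theta(p)=p$. This proves (a).
\end{proof}

\section{THE INTEGRAND AND THE INITIAL DATUM}\label{integrand}

The construction involves large constants $\Lambda$, $M$, $R'$, large integers $k_n$, a small constant $\e$, and a large integer $j_0$, which are chosen in this order. From now on $c$ and $C$ denote positive constants independent of all of them.

\subsection{The variables}
The unknown is $u=(u^0,u^1)$. Each \emph{register} $u^X$, $X=0,1$, has components
$$
(q,v,\tilde v,S,\tau)\in\C^2\times\C^N\times\C^N\times\R\times\R\,.
$$
We omit the index $X$ when possible, and write $U:=(q,v,\tilde v)$. The component $q$ is a clock, $v$ and $\tilde v$ carry the oscillations, $S$ is the signal, and $\tau$ switches a slab off when its time is over. If $F$ stands for the gradient of a register, we name some of its entries as follows:
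\begin{gather*}
\eta:=(\partial_{y_1}q_1,\partial_{y_2}q_2),\qquad f:=\partial_z\tau,\qquad s:=\partial_zS,\qquad e:=(\eta,f,s),\\
\xi:=\nabla_yv,\qquad\tilde\xi:=\nabla_y\tilde v,\qquad\Xi:=(\xi,\tilde\xi).
\end{gather*}
We also put
$$
\rho_\alpha:=|\eta_\alpha|/M\,,\qquad\omega_\alpha:=\eta_\alpha/|\eta_\alpha|\,,\qquad\st:=-\log\rho_1\,,\qquad\sr:=\rho_2/\rho_1\,.
$$

Let $\chi\in C^\infty(\R;[0,1])$ vanish on $(-\infty,1]$ and equal $1$ on $[2,\infty)$. Fix functions $\gamma,b\in C^\infty_c((0,\infty)^2;[0,1])$ of $\rho$, extended by zero, such that
\begin{gather*}
\supp\gamma\subset\{1<\st<8\}\,,\qquad\gamma=1\ \hbox{ on }\{2\le\st\le7,\ \tfrac14\le\sr\le\tfrac32\}\,,\\
\supp b\subset\{9<\st<11,\ \sr>\tfrac12\}\,,\qquad b=1\ \hbox{ at }(\st,\sr)=(10,1)\,.
\end{gather*}
We define
$$
\Gamma(e):=\gamma(\rho)\chi(f/M)\,,\qquad B(e):=b(\rho)\chi(f/M)\,,
$$
and we fix $K\ge6\|\chi'\|_\infty$ such that $(1+2e^{-2K})^{-1/2}\ge1-\delta$.

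\subsection{The initial datum}
For $j\ge j_0\ge3$ let $z_j:=2^{-j}$, $r_j:=2^{-j^2}$, $t_j:=\Lambda^2r_j^2$, and
\begin{gather*}
I_j:=\{x:|z-z_j|\le2^{-j-3}\}\,,\qquad D_j:=\{(x,t):|z-z_j|\le\Lambda r_j,\ t\le t_j\}\,,\\
D_j':=\{(x,t):|z-z_j|\le r_j,\ \tfrac12r_j^2\le t\le12r_j^2\}\,,\qquad D:=\textstyle\bigcup_jD_j\,.
\end{gather*}
The slab $I_j$ has distance at least $2^{-j-2}$ from the other ones. We take $\Lambda\ge4$, and $j_0$ so large that $\Lambda r_j<2^{-j-3}$, $t_{j+1}\le r_j^2/4$, and $(2\pi)^3t_j\le1$.

Let $\ell_1,\ell_2\in C^\infty_c((-2,2);[0,1])$, with $\ell_1=1$ on $[-1,1]$, $\supp\ell_2\subset(-1,1)$, and $\ell_2(0)=1$. Let $\ell_0\in C^\infty_c((-300,300))$, with $|\ell_0'|\le4$ and $\ell_0'=4$ on $[-100,100]$. In both registers the initial datum is $v=\tilde v=0$, $S=0$, and
$$
q_\alpha=-iM\sum_{j\ge j_0}r_j\,\ell_\alpha\Big(\frac{z-z_j}{r_j}\Big)e^{iy_\alpha/r_j}\,,\qquad\tau=M\sum_{j\ge j_0}r_j\,\ell_0\Big(\frac{z-z_j}{r_j}\Big)\,.
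$$
For $\Lambda\ge300$ the terms of each sum have disjoint supports, so $u_0$ is Lipschitz. Let $f^{\rm h}$ be the solution of the heat equation with initial value $\partial_z\tau(0)$.

\begin{lemma}\label{timer}
If $\Lambda$ and $j_0$ are large, then $f^{\rm h}\ge3M$ on every $D_j'$, and $|f^{\rm h}|\le\e_1M$ on $Q_{\sqrt t/2}(x,t)$ for every $(x,t)\notin D$ with $t\le1$.
\end{lemma}

\begin{proof}
Seen from a point of $D_j'$, the set $\{|z-z_j|\le100r_j\}$ carries more than $7/8$ of the mass of the heat kernel. This gives the first inequality. If $(x,t)\notin D$, then $d_j:=\max\{\sqrt t,|z-z_j|\}\ge\Lambda r_j$ for every $j$, and $d_j\ge2^{-j-2}$ with at most one exception. The heat kernel of $\T$ is bounded by $C/\max\{\sqrt t,|z|\}$. For $\Lambda$ large we get on $Q_{\sqrt t/2}(x,t)$
\[
|f^{\rm h}|\le CM\sum_{j\ge j_0}\frac{r_j}{d_j}\le CM\Big(\frac1\Lambda+\sum_{j\ge j_0}2^jr_j\Big)\,.\qedhere
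\]
\end{proof}

\subsection{The ranges of the signal}
For $j\ge3$ let $\lambda_j^-$ and $\lambda_j^+$ be the minimum and the maximum of $\partial_z^2\mathcal G$ on the set
$$
\{(x,t):\ \operatorname{dist}(z,2\pi\mathbb Z)\ge2^{-j-2},\ r_j^2/4\le t\le12r_j^2\}\,.
$$
Then $\lambda_j^->0$ by \eqref{pos}, and $\lambda_j^+\to0$ by the Gaussian decay.

\begin{lemma}\label{windows}
There are compact intervals $J_n\subset(0,\infty)$, $n\ge1$, accumulating only at $0$, with the following properties. Intervals whose indices have the same parity are disjoint. For every $j\ge3$ and $0<\mu\le1$, the interval $[\lambda_j^-\mu,3\lambda_j^+\mu]$ is contained in some $J_n$.
\end{lemma}

\begin{proof}
Take $\sigma_0>3\sup_j\lambda_j^+$. Choose $0<\sigma_{i+1}\le\sigma_i/2$ such that $\sigma_{i+1}\le\sigma_i\lambda_j^-/(3\lambda_j^+)$ for the finitely many $j$ with $3\lambda_j^+\ge\sigma_i$. If $\sigma_i<3\lambda_j^+\mu\le\sigma_{i-1}$, then $\lambda_j^-\mu\ge\sigma_{i+1}$. Hence we can take $J_n:=[\sigma_{2n+1},\sigma_{2n-2}]$.
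\end{proof}

Choose open intervals $O_n$, with $J_n\subset O_n\subset\subset(0,\infty)$, which are disjoint for indices of the same parity. Fix nonnegative functions $\chi_n,\tilde\chi_n,\psi_n'\in C^\infty_c(O_n)$ such that $\chi_n=\tilde\chi_n=1$ and $\psi_n'=0$ near $J_n$, and
$$
\chi_n\le1\,,\qquad\tilde\chi_n\ge\chi_n+M|\chi_n'|\,,\qquad\psi_n'\ge1\ \hbox{ on }\supp\chi_n'\cup\supp\tilde\chi_n'\,.
$$
Let $\psi_n$ be the primitive of $\psi_n'$ which vanishes at $0$.

\subsection{The energy density}
Fix $R$ such that $|\Xi|\le R$ whenever all entries of $\Xi$ have modulus at most $2N$. Let $\Phi(\Xi):=\phi_0(|\Xi|)$, where $\phi_0$ is smooth and convex, $\phi_0=0$ on $[0,R]$, and $\phi_0''=1$ on $[2R,\infty)$. Let $\Psi$ be an even function on $\R$ with the same properties as $\phi_0$, with $R'\ge1$ in place of $R$. The convex part of the energy of a register is
$$
W_0(F):=\tfrac12|\nabla_yq|^2+\tfrac12|\nabla S|^2+\tfrac12|\nabla\tau|^2+\Phi(\Xi)+\sum_\iota\Psi(\partial_zU^\iota)\,,
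$$
where $U^\iota$ runs over the real components of $U$.

Let $\kappa$ be smooth, equal to $1$ on $[0,3R]$ and to $0$ on $[4R,\infty)$. We put $P(\xi):=\e_0\kappa(|\xi|)P_0(\xi)$. Since $D^2\Phi\ge c$ for $|\Xi|\ge2R$, we can fix $\e_0>0$ so that
\begin{equation}\label{cut}
\tfrac12\Phi+\beta(P-\e_0P_0)\ \hbox{ is convex for }0\le\beta\le1\,.
\end{equation}
This function vanishes for $|\Xi|\le R$. Note that $P(0)=0$ and that $P$ has a constant value $P_{\mathcal C}$ on $\mathcal C$.

Next we define the term which creates oscillations of frequency $k=k_n$ when $s\in J_n$. Let $L:=(\log k)^2$ and $w(\rho):=L^{-1}+(1-L^{-1})\chi(\st-3)$, and let
\begin{align*}
|\Xi|_k^2&:=\sum_l\big(|\xi_{l2}|^2+|\tilde\xi_{l2}|^2+|\xi_{l1}-l\xi_{l2}|^2+|\tilde\xi_{l1}-(l+\tfrac1k)\tilde\xi_{l2}|^2\big)\,,\\
\mathcal J(\Xi)&:=\sum_l\big(\xi_{l1}\overline{\tilde\xi_{l2}}-\xi_{l2}\overline{\tilde\xi_{l1}}\big)\,,\qquad
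\Sigma:=\re\sum_l\overline{\omega_1^{kl}\omega_2^k}\,(\xi_{l2}+\overline{\omega_1}\,\tilde\xi_{l2})\,.
\end{align*}
The norms $|\cdot|_k$ are uniformly equivalent to $|\cdot|$, and the real and imaginary parts of $\mathcal J$ are null forms. With
$$
\beta_0:=\frac{\Gamma^2\chi_n(s)^2}{k^2}\,,\qquad\beta_1:=\frac{K\Gamma^2\tilde\chi_n(s)^2}{8Nk^2w^4}\,,\qquad\beta_2:=\frac{\Gamma^2\chi_n(s)^2}{k}\Big(1+\frac Kw\Big)\omega_1\,,
$$
we set
$$
A_n:=\kappa(|\Xi|)\Big\{\tfrac12\beta_0|\Xi|_k^2-k^{-n}\beta_0\Sigma+\beta_1|\Xi|_k^4+\re(\beta_2\mathcal J(\Xi))\Big\}+k^{-1/2}\Gamma^2\psi_n(s)\,.
$$
The term with $\Sigma$ produces a tiny oscillation, the term with $\mathcal J$ amplifies it, and the quartic term stops its growth. The last term makes $A_n$ nondecreasing in $s$.

We write $o(1)$ for quantities which tend to $0$ as $k\to\infty$, with $n$ and $M$ fixed. Every derivative costs at most a power of $L$, except on $\Sigma$, where it costs a factor $k$. Hence $\|A_n\|_{C^{n+1}}=o(1)$. The $s$-derivative of the first part of $A_n$ is bounded by $o(1)k^{-1/2}\Gamma^2\psi_n'$. Therefore, if the $k_n$ are large enough, the functions
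$$
A^X:=\sum_{n\equiv X\ ({\rm mod}\ 2)}A_n
$$
are bounded with all their derivatives, $\|A^X\|_{C^2}\le1$, $\sum_nk_n^{-1/2}\|\psi_n\|_\infty\le1$, and
\begin{equation}\label{read}
0\le\partial_sA^X\le\tfrac12\min\{|s|,s^2\}\,,\qquad DA^X=0\ \hbox{ for }s=0\,.
\end{equation}

Finally, let $h\in C^\infty_c(\C^{N\times2}\setminus\mathcal C;[0,1])$ with $h(0)=1$, and let $H(F):=B(e)^2h(\xi)$. We define $W^X:=W_0+A^X+B^2P$ and, for $0<\e\le1$,
\begin{equation}\label{defW}
W(F^0,F^1):=W^0(F^0)+W^1(F^1)+\e\arctan(s^0+s^1)\,H(F^0)H(F^1)\,.
\end{equation}
It is clear that $W$ satisfies condition (a) of Theorem~\ref{main}.

\subsection{Polyconvexity}
The function $W^X$ is the sum of a convex function and of
$$
V_1:=\tfrac14|e|^2+\tfrac12\Phi+A^X\,,\qquad V_2:=\tfrac14|e|^2+\tfrac12\Phi+B^2P\,.
$$

\begin{lemma}\label{V1}
If $M$ and the $k_n$ are large, then for every $F$ and $F_*$
$$
V_1[F,F_*]\ge2\re(\beta_{2*}\mathcal J(\hat\Xi))+\tfrac12\beta_{0*}|\hat\Xi|_k^2\,.
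$$
The right-hand side refers to the index $n\equiv X$ with $s_*\in O_n$, and is zero if there is no such index.
\end{lemma}

\begin{proof}
If $|\Xi|>3R$ or $|\Xi_*|>3R$, at least one fifth of the segment joining these points lies in $\{|\Xi|\ge2R\}$. Hence $\Phi[\Xi,\Xi_*]\ge c|\hat\Xi|^2$, and it is enough to make $D^2A^X$, $\beta_0$, and $\beta_2$ small.

Let now $|\Xi|,|\Xi_*|\le3R$. In this region $A_n$ is a polynomial in $\Xi$, whose coefficients are functions of $e$ with second derivatives of size $o(1)$. The gradients of $\beta_0$ and of the coefficients of $k^{-n}\beta_0\Sigma$ are bounded by $o(1)\sqrt{\beta_0}$. Moreover
$$
|D\beta_1|\le o(1)\sqrt{\beta_1}\,,\qquad|D\beta_2|\le\frac{C\,\Gamma}{kw^2}\Big(\frac{\chi_n}M+|\chi_n'|\Big)\le\frac CM\sqrt{\beta_1}\,.
$$
Put $Z:=(|\Xi|+|\Xi_*|)|\hat\Xi|$. For $\varphi=|\Xi|_k^4$ we have $\varphi[\Xi,\Xi_*]\ge cZ^2$. For this function and for $\varphi=\mathcal J$ we have $|\varphi-\varphi_*|+|D\varphi\cdot\hat\Xi|\le CZ$. Applying \eqref{prod2} to each term, we obtain
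\begin{align*}
A_n[F,F_*]&-2\re(\beta_{2*}\mathcal J(\hat\Xi))\\
&\ge\beta_{0*}|\hat\Xi|_k^2+c\beta_{1*}Z^2-o(1)\sqrt{\beta_{0*}}\,|\hat e||\hat\Xi|-\frac CM\sqrt{\beta_{1*}}\,|\hat e|Z-o(1)|\hat e|^2\\
&\ge\tfrac12\beta_{0*}|\hat\Xi|_k^2-\big(CM^{-2}1_{O_n}(s_*)+o(1)\big)|\hat e|^2\,.
\end{align*}
We take $CM^{-2}\le1/4$, make the last $o(1)$ smaller than $2^{-n-2}$, and sum over $n\equiv X$.
\end{proof}

\begin{lemma}\label{V2}
Let $d^2:=|\hat e|^2+B_*^2|\hat\xi|^2$. If $M$ is large, the following statements hold.
\begin{itemize}
\item[(a)] For every $F_*$ there is a null form $\Nf$ with $V_2(F|F_*)\ge\Nf(\hat\xi)+cd^2$ for every $F$.
\item[(b)] Let $|\Xi_*|\le R$, and let either $B_*=0$ or $\xi_*=\xi(a,y)\in\mathcal C$. Then for every $F$
$$
V_2[F,F_*]\ge\e_0B_*^2\Nf_y(\hat\xi)+cd^2\,,\qquad|DH(F)\cdot\hat F|+H(F)|\hat e|\le Cd^2\,.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Apply \eqref{prod1} or \eqref{prod2} to $B^2P$. Since $P$ has compact support, all terms after the first are bounded by $CM^{-1}B_*|\hat e||\hat\xi|+CM^{-2}|\hat e|^2\le CM^{-1}d^2$. The estimates for $V_2$ then follow from \eqref{cut}, with $\beta=B_*^2$, and from Lemma~\ref{pot}.

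The left-hand side of the last inequality vanishes unless $\xi\in\supp h$. In that case it is at most $C(B|\hat e|+B^2)\le C(|\hat e|^2+B_*^2)$, and $|\hat\xi|\ge c$ if $B_*\ne0$.
\end{proof}

\begin{lemma}\label{poly}
If $\e$ is small, $W$ is polyconvex.
\end{lemma}

\begin{proof}
The last term of \eqref{defW} is $\e\beta\varphi$, with $\beta=\arctan(s^0+s^1)B(e^0)^2B(e^1)^2$ and $\varphi=h(\xi^0)h(\xi^1)$. We have $|\beta|^{1/2}+|D\beta|\le CB(e^0)B(e^1)$ and $|D^2\beta|\le C$. By \eqref{prod1} the remainder of this term is bounded by $C\e$ times the sum of the quantities $d^2$ of the two registers. Hence Lemmas~\ref{V1} and~\ref{V2}(a) bound $W(\cdot|F_*)$ from below by a null form of the increment.
\end{proof}

\section{THE REFERENCE SOLUTIONS}\label{reference}

In this section we describe the response of a slab to a signal with values in $J_n$.

\begin{lemma}\label{ref}
If $M$, $R'$, and the $k_n$ are large, then for every $j\ge j_0$ and $n\equiv X$ there exists a smooth function $U_*=(q,v,\tilde v)$ on $\T^3\times[0,\infty)$, supported in $\{|z-z_j|\le2r_j\}$, which agrees with the initial datum on $I_j$ for $t=0$ and has the following properties.
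\begin{itemize}
\item[(a)] $|\Xi|\le R$, $\rho$ does not depend on $y$, and $\eta_\alpha=M\rho_\alpha e^{iy_\alpha/r_j}$. Moreover $\gamma(\rho)=b(\rho)=0$ outside $D_j'$.
\item[(b)] Where $b(\rho)\ne0$ we have $\xi=\xi(a,k_ny/r_j)$ with $|a-1|\le\delta$.
\item[(c)] Let $F_*=\nabla(U_*,S_*,\tau_*)$ on a time interval, with $s_*\in J_n$ and $f_*\ge2M$ at the points of $D_j'$. Then on this interval $\partial_tU_*$ is the divergence of the $U$-rows of $DW^X(F_*)$, and the derivatives of $A^X+B^2P$ with respect to $s$ and $f$ vanish at $F_*$.
\end{itemize}
\end{lemma}

\begin{proof}
The equations are invariant under the scaling $u\mapsto r\,u(x/r,t/r^2)$, and $1/r_j$ is an integer. We may thus work on $\T^2\times\R$ with $r_j=1$ and $z_j=0$. Put $k:=k_n$ and $E_l:=e^{ik(ly_1+y_2)}$. We look for $U_*$ in the form
$$
q_\alpha=-iM\rho_\alpha(z,t)e^{iy_\alpha}\,,\qquad v_l=\frac{a(z,t)}{ik}E_l\,,\qquad\tilde v_l=e^{iy_1}v_l\,.
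$$
Then $\xi=\xi(a,ky)$, $|\Xi|_k^2=2Na^2$, $\Sigma=2Na$, and $\omega_1\mathcal J(\Xi)=-Na^2/k$.

\emph{Step 1: reduction to ordinary differential equations.} Suppose for the moment that (a) and (b) hold and that $|\partial_zU_*|\le R'$. Then $\Phi$, $\Psi$, and $DP$ give no stress. Under the hypotheses of (c), the functions $\chi(f/M)$, $\chi_n$, $\tilde\chi_n$ can be replaced by $1$, and the $\psi_{n'}$, $n'\equiv X$, by their constant values on $J_n$. This gives the last assertion of (c).

The stress on $v_l$, written as a vector in the $y$-plane, is
$$
\big(\beta_0(a-k^{-n})+8N\beta_1a^3\big)(0,1)E_l+|\beta_2|\,a\,(1,-l-\tfrac1k)E_l\,.
$$
For $\tilde v_l$ one replaces $E_l$ by $e^{iy_1}E_l$ and $(1,-l-\frac1k)$ by $(-1,l)$. Taking the divergence, we see that all these equations reduce to
\begin{equation}\label{odea}
\dot a=\gamma(\rho)^2(k^{-n}+\mu a)\,,\qquad\mu:=\frac Kw\Big(1-\frac{a^2}{w^3}\Big)\,,\qquad a(0)=0\,.
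\end{equation}
The derivatives of $\Sigma$ and $\re(\omega_1\mathcal J)$ with respect to the arguments of $\omega_1,\omega_2$ vanish on our functions. Therefore the equation for $q$ reduces to
\begin{equation}\label{oderho}
\dot\rho=-\rho-M^{-2}\nabla_\rho\mathcal V(\rho,a)\,,\qquad\rho(0)=(\ell_1(z),\ell_2(z))\,,
\end{equation}
where, for a constant $c_n\in[0,1]$,
$$
\mathcal V:=\frac{N\gamma^2}{k^2}\Big(\frac{Ka^4}{2w^4}-\frac{Ka^2}w-2k^{-n}a\Big)+c_n\gamma^2+P_{\mathcal C}b^2\,.
$$
We now define $(\rho,a)$ by \eqref{odea} and \eqref{oderho}, and verify the properties we have assumed.

\emph{Step 2: the amplitude.} Since $w\le1$ and $K\ge1$, we have $0\le a\le1+k^{-n}\le1+\delta$. Thus the solution is global and $|\Xi|\le R$. The first two derivatives of $\mathcal V$ in $\rho$ are bounded by $C$, and $\mathcal V$ vanishes near the axes, so that $\rho_\alpha\ge0$.

If $\ell_2(z)=0$, then $\rho_2$, $a$, $\gamma(\rho)$, and $b(\rho)$ vanish identically. Otherwise $|z|<1$ and $\ell_1(z)=1$. For $M$ large and $t\le12$ we then have
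$$
|\st-t|\le\tfrac1{10}\,,\qquad|\sr-\ell_2(z)|\le\tfrac1{10}\,,\qquad|\dot\st|\le2\,.
$$
For $t\ge12$ we have $\dot\rho=-\rho$, $\dot a=0$, and $\gamma=b=0$. This proves (a).

Suppose that $b(\rho(z,t))\ne0$ for some $t$. Then $t>8$ and $\ell_2(z)\ge2/5$. Hence $\gamma=1$ on the time interval $[5/2,13/2]$. Moreover $w=1/L$ up to time $7/2$, $w=1$ from time $11/2$ on, and $3|\dot w|\le K$. On $[5/2,3]$ we have $\dot a\ge k^{-n}$ whenever $a\le L^{-3/2}$, so that $a(3)\ge k^{-n}/2$. On $[3,13/2]$ the function $Y:=w^3/a^2$ satisfies
$$
\dot Y\le\frac{3\dot w}wY-\frac{2K}w(Y-1)\le-\frac Kw(Y-2)\,.
$$
Thus $Y(7/2)\le2+4k^{2n}e^{-KL/2}\le3$ for $k$ large, and then $Y(11/2)\le3$. Afterwards $\dot Y\le-2K\gamma^2(Y-1)$, which gives $a^{-2}\le1+2e^{-2K}$ from time $13/2$ on. This proves (b).

\emph{Step 3: the derivative in $z$.} It is enough to consider $t\le12$. Since $\mu\le KL$, the function $a_1:=a+k^{-n}/(KL)$ satisfies $\dot a_1\ge\gamma^2\mu a_1$. The derivative of the right-hand side of \eqref{odea} with respect to $a$ is at most $\gamma^2\mu$, and its gradient in $\rho$ is bounded by $CL^5a_1$. Therefore
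$$
\frac d{dt}\frac{|\partial_za|}{a_1}\le CL^5|\partial_z\rho|\,,\qquad\frac d{dt}|\partial_z\rho|\le C|\partial_z\rho|+CL^5k^{-2}|\partial_za|\,.
$$
For $k$ large we get $|\partial_z\rho|\le C$ and $|\partial_za|\le CL^5\le k$. Hence $|\partial_zU_*|\le CM$, and we take $R'$ larger than this bound.
\end{proof}

\section{PROOF OF THE MAIN RESULT}\label{proofmain}

In view of Lemma~\ref{poly}, only part (b) of Theorem~\ref{main} remains to be proved. Throughout this section we assume, by contradiction, that $u$ is a weak solution on $(0,T)$, with $T\le1$. We put $F^X:=\nabla u^X$ and introduce the \emph{source}
$$
g:=\frac{\e H(F^0)H(F^1)}{1+(s^0+s^1)^2}\,,\qquad0\le g\le1\,.
$$
The equations for $S^X$ and $\tau^X$ give
\begin{equation}\label{sf}
s^X=\Ht g_S^X\,,\qquad f^X=f^{\rm h}+\Ht g_\tau^X\,,
\end{equation}
where $g_S^X:=g+\partial_sA^X(F^X)\ge0$ and $g_\tau^X:=\partial_{f^X}W(\nabla u)-f^X$. Note that $|g_\tau^X|\le C$.

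\subsection{Localization}
\begin{lemma}\label{local}
If $M$ and $j_0$ are large, the stress on $u^X$ equals $DW_0(F^X)$ a.e.\ outside $D$; in particular $g$, $g_S^X$, and $g_\tau^X$ vanish there. Moreover $U^X$ and its stress vanish outside the slabs $I_j$, and in a neighbourhood of the boundary of each slab.
\end{lemma}

\begin{proof}
Where $f^X\le M$, the stress on $u^X$ equals $DW_0(F^X)$. By Lemmas~\ref{epsreg} and~\ref{timer}, applied to $f^X/M$, this inequality holds a.e.\ outside $D$.

Since $DW(F)-F$ is bounded and $u_0$ is Lipschitz, Duhamel's formula gives $|u(x,t)-u_0(x)|\le C'\sqrt t$, with $C'$ independent of $j_0$. Hence $|U^X|\le C''r_j$ on $D_j$, with $C''$ independent of $j$ and $j_0$. Let
$$
\Upsilon(z):=\sum_{j\ge j_0}\big(C''r_j-(|z-z_j|-\Lambda r_j)_+\big)_+\,.
$$
For $j_0$ large the $j$-th term is supported in the interior of $I_j$, so that $|\Upsilon'|\le1$.

We test the equation for a real component $U^\iota$ with $(U^\iota-\Upsilon)_+$, which vanishes on $D$ and at $t=0$. Outside $D$ the $y$-part of the stress is a nonnegative multiple of $\nabla_yU^\iota$, and $\Psi'(\partial_zU^\iota)(\partial_zU^\iota-\Upsilon')\ge0$. Thus $\|(U^\iota-\Upsilon)_+\|_{L^2}$ is nonincreasing, and $U^\iota\le\Upsilon$. In the same way $U^\iota\ge-\Upsilon$.
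\end{proof}

\subsection{Uniqueness in a slab}
Given $j$ and $X$, let $S_*$ and $\tau_*$ be the solutions of the linear equations for $S^X$ and $\tau^X$, with the same initial values, in which $g_S^X$ and $g_\tau^X$ are set equal to zero on $I_j$. We call
$$
s_j^X:=\partial_zS_*=\Ht(g_S^X1_{\T^3\setminus I_j})
$$
the \emph{incoming signal}. By Lemma~\ref{local}, \eqref{far}, and Lemma~\ref{timer}, for $M$ large
\begin{equation}\label{on}
\partial_z\tau_*\ge3M-C\ge2M\qquad\hbox{on }D_j'\cap\{t<T\}\,.
\end{equation}
The next lemma makes no assumption on the other register.

\begin{lemma}\label{unique}
If $\e$ is small, the following holds. Let $T'\le T$ and $n\equiv X$, and assume that $s_j^X\in J_n$ on $D_j'\cap\{t<T'\}$. Then $g=g_S^X=0$ a.e.\ in $I_j\times(0,T')$.
\end{lemma}

\begin{proof}
Let $U_*$ be given by Lemma~\ref{ref}, let $F_*:=\nabla(U_*,S_*,\tau_*)$, and let
$$
\phi:=(1_{I_j}U^X-U_*,\ S^X-S_*,\ \tau^X-\tau_*)\,.
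$$
By Lemma~\ref{local} we have $\phi\in L^2(0,T';H^1)$, and $\phi(0)=0$. By \eqref{on} we can apply Lemma~\ref{ref}(c). Subtracting the equations and testing with $\phi$, we obtain
$$
\frac12\frac d{dt}\|\phi\|_{L^2}^2+\int_{I_j}W^X[F^X,F_*]\,dx\le C\e\int_{I_j}\big(|DH(F^X)\cdot\hat F|+H(F^X)|\hat e|\big)\,dx\,.
$$
Here we have dropped the nonnegative integral of $|\nabla\phi|^2$ outside $I_j$.

By Lemma~\ref{ref}(a),(b), the point $F_*$ satisfies the hypotheses of Lemma~\ref{V2}(b). For $\e$ small the right-hand side is therefore absorbed. Using also Lemma~\ref{V1}, we get
\begin{multline*}
\frac12\frac d{dt}\|\phi\|_{L^2}^2+c\int_{I_j}\big(k_n^{-2}\gamma_*^2|\hat\Xi|^2+b_*^2|\hat\xi|^2\big)\,dx\\
\le-\int_{I_j}\big(2\re(\beta_{2*}\mathcal J(\hat\Xi))+\e_0b_*^2\,\Nf_{k_ny/r_j}(\hat\xi)\big)\,dx\,.
\end{multline*}
The functions $\gamma_*$, $b_*$, $w_*$ do not depend on $y$, and $\beta_{2*}=k_n^{-1}\gamma_*^2(1+K/w_*)e^{iy_1/r_j}$. By \eqref{parts}, applied for a.e.\ $z$, the right-hand side is at most
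$$
C_{j,n}\int_{I_j}|\phi|\big(\gamma_*^2|\hat\Xi|+b_*^2|\hat\xi|\big)\,dx\,.
$$
The inequalities of Young and Gronwall give $\phi=0$. Hence $F^X=F_*$ on $I_j\times(0,T')$. The conclusion follows, because $H(F_*)=0$ and $\partial_sA^X(F_*)=0$ by Lemma~\ref{ref}(b),(c).
\end{proof}

For $T'\le r_j^2/2$ the hypothesis on the signal is empty. Hence, for every $j\ge j_0$,
\begin{equation}\label{early}
g=g_S^0=g_S^1=0\qquad\hbox{a.e.\ in }I_j\times(0,\min\{T,r_j^2/2\})\,.
\end{equation}

\subsection{The contradiction}
\begin{proof}[Proof of Theorem~\ref{main}]
Consider any $j\ge j_0$ with $t_j\le T$. Let $\Omega_j:=\T^3\times(0,t_{j+1})$ and
$$
\mu_j:=\int_{\Omega_j}g\,dx\,dt\le1\,.
$$
By \eqref{sf}, \eqref{L2}, and \eqref{read} we have $\|s^X\|\le\|g\|+\frac12\|s^X\|$ in $L^2(\Omega_j)$. As $0\le g\le1$, this gives the first of the inequalities
\begin{equation}\label{mass}
\|s^X\|_{L^2(\Omega_j)}^2\le4\mu_j\,,\qquad\mu_j\le\int_{\Omega_j}g_S^X\,dx\,dt\le3\mu_j\,,
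\end{equation}
and the second follows from \eqref{read}.

\emph{Step 1: $\mu_j>0$.} Suppose that $\mu_j=0$. By \eqref{mass} we have $s^0=s^1=0$ in $\Omega_j$. By \eqref{read} and \eqref{defW}, the stresses on $U^X$ and $\tau^X$ in $\Omega_j$ are then those of $W_0+B^2P$. Lemma~\ref{pot}(a) and \eqref{cut} give $D\Phi(\Xi)\cdot\Xi+B^2DP(\xi)\cdot\xi\ge0$. Testing with $(v,\tilde v)$, we obtain $v=\tilde v=0$ in both registers.

Since $P(0)=0$, we deduce that $f^X=f^{\rm h}$, and that $q$ solves the gradient flow of the convex energy $\frac12|\nabla_yq|^2+\sum_\iota\Psi(\partial_zq^\iota)$. By monotonicity its solution is unique. It is obtained by multiplying the $i$-th term of the initial datum by $\exp(-t/r_i^2)$. Near the set $\{z=z_{j+1},\ t=10r_{j+1}^2\}\subset\Omega_j$ we therefore have $B>0$ and $h(\xi)=1$ in both registers. Thus $g>0$ on an open subset of $\Omega_j$, against the assumption.

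\emph{Step 2: $g=0$ a.e.\ in $I_j\times(0,T)$.} By Lemma~\ref{local} and \eqref{early}, the slabs $I_i$ with $i<j$ do not contribute to $g_S^X$ before time $12r_j^2$, and $I_j$ does not contribute before time $t_{j+1}$. The slabs with $i>j$ do not contribute after time $t_{j+1}$. Hence on $D_j'$
$$
s_j^X(x,t)=\int_{\Omega_j}\partial_z^2\mathcal G(x-x',t-t')\,g_S^X(x',t')\,dx'\,dt'\,,
$$
and on the support of the integrand $|z-z'|\ge2^{-j-2}$ and $r_j^2/4\le t-t'\le12r_j^2$. Since $g_S^X\ge0$, from \eqref{mass} we get
$$
\lambda_j^-\mu_j\le s_j^X\le3\lambda_j^+\mu_j\qquad\hbox{on }D_j'\,,\quad X=0,1\,.
$$
By Step 1 and Lemma~\ref{windows}, both incoming signals take their values in the same interval $J_n$. It remains to apply Lemma~\ref{unique}, with $T'=T$, to the register $X\equiv n$.

\emph{Step 3.} Step 2 applies to every index $i>j$, so $g$ vanishes in all these slabs. By \eqref{early} it vanishes in the other slabs up to time $t_{j+1}$, and by Lemma~\ref{local} it vanishes outside the slabs. Hence $\mu_j=0$, which contradicts Step 1.
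\end{proof}

\section{THE DISCRETE-TIME PROBLEMS WITH IMPULSES}\label{discrete}

Here $W$ is any function as in Theorem~\ref{impulse}, and $\|\cdot\|$ is the norm of $L^2(\T^n;\R^m)$. We use the following special case of \cite[Lemma~4.11]{DFT}.

\begin{lemma}\label{stress}
If $u_k\rightharpoonup u$ weakly in $H^1$ and $\E(u_k)\to\E(u)$, then $DW(\nabla u_k)\rightharpoonup DW(\nabla u)$ weakly in $L^2$.
\end{lemma}

As in \cite{DFT}, the convergence of the energies will come from a minimality property which is uniform in the time step. To obtain it we give the dissipation a linear growth.

\begin{proof}[Proof of Theorem~\ref{impulse}]
Fix $\lambda>0$ with $\E(u_0)-\inf\E\le\lambda\e$. Let $\mathcal D(v):=\frac12\|v\|^2$ if $\|v\|\le\lambda$, and $\mathcal D(v):=\lambda\|v\|-\frac12\lambda^2$ otherwise. This functional is convex, of class $C^1$, and $\lambda$-Lipschitz on $L^2$. Moreover
\begin{equation}\label{diss}
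\|v-\mathcal D'(v)\|=(\|v\|-\lambda)_+\le\mathcal D(v)/\lambda\,.
\end{equation}
Let $u_k^0:=u_0$, and let $u_k^i$ be a minimizer in $H^1$ of
$$
u\mapsto\E(u)+k^{-1}\mathcal D\big(k(u-u_k^{i-1})\big)\,.
$$
With $v_k^i:=k(u_k^i-u_k^{i-1})$, minimality gives
\begin{gather}
\E(u_k^i)+k^{-1}\mathcal D(v_k^i)\le\E(u_k^{i-1})\,,\qquad\mathcal D'(v_k^i)=\dive DW(\nabla u_k^i)\,,\label{disc}\\
\E(u_k^i)\le\E(v)+\lambda\|v-u_k^i\|\qquad\hbox{for every }v\in H^1\,.\label{stab}
\end{gather}
Put $u_k(t):=u_k^{\lfloor kt\rfloor}$ and $\mathcal I_k(t):=k^{-1}\sum_{1\le i\le kt}(v_k^i-\mathcal D'(v_k^i))$. By \eqref{diss} and \eqref{disc}, the total variation of $\mathcal I_k$ is at most $\e$. On bounded time intervals the functions $u_k$ are uniformly bounded in $H^1$ and have uniformly bounded variation in $L^2$. By Helly's theorem there is a subsequence such that, for every $t$, $u_k(t)\rightharpoonup u(t)$ in $H^1$ and $\mathcal I_k(t)\rightharpoonup\mathcal I(t)$ in $L^2$. The total variation of $\mathcal I$ is at most~$\e$.

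Taking $v=u(t)$ in \eqref{stab} and using lower semicontinuity, we get $\E(u_k(t))\to\E(u(t))$ for every $t$. In particular $\E(u(t))$ is nonincreasing. By Lemma~\ref{stress}, $DW(\nabla u_k(t))\rightharpoonup DW(\nabla u(t))$ in $L^2$ for every $t$. Summing the equations in \eqref{disc}, we obtain
$$
u_k(t)=u_0+\int_{1/k}^{(\lfloor kt\rfloor+1)/k}\dive DW(\nabla u_k(t'))\,dt'+\mathcal I_k(t)\,.
$$
We test this identity with a function in $H^1$ and pass to the limit by dominated convergence.
\end{proof}

\end{document}
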